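\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\begin{document}

\title[Progressions in Riesz sequences]{The sharp step of arithmetic progressions in Riesz sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cS$ be a subset of the circle of positive measure. Londner and Olevski\u{\i} showed that $L^2(\cS)$ has a Riesz sequence of exponentials whose frequencies contain, for infinitely many $N$, a progression of length $N$ and step $O(N)$, and that step $O(N^{1-\eps})$ is in general impossible.

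We find the exact threshold. Every $\cS$ has an almost orthogonal system of exponentials whose frequencies contain a progression of every length $N$, with non-decreasing steps $\ell_N$ such that $\sum\ell_N/N^2<\infty$. Thus $\ell_N=o(N)$, and $\ell_N<N/\log N$ infinitely often. The summability condition is best possible. The argument also proves Khintchine's theorem with a moving target, conjectured by Hauke and Ram\'irez.
\end{abstract}

\subjclass[2020]{Primary 42C15; Secondary 11J83, 11B25}
\keywords{Riesz sequences, Arithmetic progressions, Khintchine's theorem}

\maketitle

\section{Introduction}

Our notation is as follows.

$\bbT=\bbR/\bbZ$ -- the circle, and $e(t):=e^{2\pi it}$.

$\cS$ -- a measurable subset of $\bbT$, of Lebesgue measure $|\cS|>0$.

$E(\Lambda):=\{e(\lambda t)\}_{\lambda\in\Lambda}$ -- the exponential system with frequencies $\Lambda\subset\bbZ$.

$\norm{x}$ -- the distance from a real number $x$ to $\bbZ$.

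$[X]:=\{1,\ldots,X\}$, for $X\in\bbN$.

$C$, $C(\eps)$ -- positive constants, respectively absolute and depending only on $\eps$.

\medskip
The system $E(\Lambda)$ is a \emph{Riesz sequence} (RS) in $L^2(\cS)$, with bounds $0<c_1\le c_2$, if all finite sums satisfy
\[
c_1\sum_{\lambda\in\Lambda}|a_\lambda|^2\le\int_{\cS}\Big|\sum_{\lambda\in\Lambda}a_\lambda e(\lambda t)\Big|^2dt\le c_2\sum_{\lambda\in\Lambda}|a_\lambda|^2 .
\]

J. Bourgain and L. Tzafriri \cite{BT} showed that every $\cS$ has a RS with $\Lambda$ of positive density. From the solution of the Kadison--Singer problem \cite{MSS}, M. Bownik and I. Londner \cite{BL} obtained one whose gaps are at most $C/|\cS|$. Such sets contain long arithmetic progressions. We ask how small the step $\ell$ of these progressions can be, compared with their length $N$.

M. Bownik and D. Speegle (\cite{BS}, Thm. 4.16) found a set $\cS$ for which steps $\ell=o(N^{1/2}\log^{-3}N)$ are impossible. I. Londner and A. Olevski\u{\i} located the critical exponent (\cite{LO}, Thms. 1--3):

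\smallskip\noindent
\emph{For a certain $\cS$, no RS contains arbitrarily long progressions with $\ell=O(N^\alpha)$, $\alpha<1$. Every $\cS$ has a RS containing progressions with $\ell=O(N)$ for infinitely many $N$. It also has a RS containing progressions of all lengths, with $\ell=O(N^\alpha)$ for each $\alpha>1$.}

\smallskip
Later Londner \cite{L} showed that each $\alpha\in(0,1]$ is the optimal exponent of some particular set. For general $\cS$ we know of no improvement on \cite{LO}.

The question turns out to be tied to metric Diophantine approximation. The theorem of A. Khintchine, in the inhomogeneous form due to P. Sz\"usz \cite{Sz}, reads:

\smallskip\noindent
\emph{Let $\psi\ge0$ be non-increasing, $\sum\psi(q)=\infty$ and $\gamma\in\bbR$. Then for almost every $t$ the inequality $\norm{qt-\gamma}<\psi(q)$ has infinitely many solutions $q\in\bbN$.}

\smallskip
M. Hauke and F. Ram\'irez (\cite{HR}, Conj. 2) conjectured that $\gamma$ may be replaced by an arbitrary sequence $\gamma_q$, a ``moving target''. G. Michaud and F. Ram\'irez \cite{MR} proved this when $\gamma_q$ takes finitely many values. They also proved it under extra divergence, for instance when $\sum_{q\ge2}\psi(q)(\log q)^{-1/2-\eps}=\infty$.

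\section{Results}

The possible size of the step is governed by the convergence of one series. We begin with the easy direction, which comes from adjusting the parameters in the construction of \cite{LO}.

\begin{thm}\label{t:neg}
Let $\varphi:\bbN\to[1,\infty)$ be non-decreasing, with $\sum\varphi(N)/N^2<\infty$, and let $0<\eps<1$. There is a compact set $\cS$, $|\cS|>1-\eps$, with the following property. If $\Lambda$ contains progressions of length $N$ and step $O(\varphi(N))$ for infinitely many $N$, then $E(\Lambda)$ is not a RS in $L^2(\cS)$.
\end{thm}

Our main result says that there is no other obstruction.

\begin{thm}\label{t:main}
Let $\cS\subset\bbT$ and $0<\eps<|\cS|$. There is a set $\Lambda\subset\bbZ$ such that:
\begin{enumerate}
\item[(i)] For every $N\in\bbN$, $\Lambda$ contains a progression of length $N$ and step $\ell_N$, where $1\le\ell_1\le\ell_2\le\ldots$ and
\[
\sum_{N=1}^\infty\frac{\ell_N}{N^2}\le C(\eps).
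\]
\item[(ii)] $E(\Lambda)$ is a RS in $L^2(\cS)$ with bounds $|\cS|-\eps$ and $|\cS|+\eps$.
\end{enumerate}
\end{thm}

Since $\ell_N/N\le\sum_{n\ge N}\ell_n/n^2$, property (i) gives $\ell_N=o(N)$ along \emph{all} $N$. It also gives, for example, $\ell_N<N/(\log N\log\log N)$ infinitely often. So a single set $\Lambda$ improves both positive results of \cite{LO}. Theorems \ref{t:neg} and \ref{t:main} together settle both versions of the problem.

\begin{thm}\label{t:iff}
Let $\varphi:\bbN\to[1,\infty)$ be non-decreasing.
\begin{enumerate}
\item[(a)] Every $\cS$ has a RS whose frequencies contain progressions of length $N$ and step $O(\varphi(N))$ for infinitely many $N$ if and only if $\sum\varphi(N)/N^2=\infty$.
\item[(b)] Every $\cS$ has a RS whose frequencies contain such progressions for all $N$ if and only if $\inf\varphi(N)/N>0$.
\end{enumerate}
\end{thm}

By (b), the convergence $\ell_N/N\to0$ has no rate common to all $\cS$.

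The main lemma behind Theorem \ref{t:main} also proves the conjecture of Hauke and Ram\'irez.

\begin{thm}\label{t:kh}
Let $\psi:\bbN\to[0,\infty)$ be non-increasing, with $\sum\psi(q)=\infty$, and let $\{\gamma_q\}$ be any real sequence. Then for almost every $t$ there are infinitely many $q\in\bbN$ with $\norm{qt-\gamma_q}<\psi(q)$.
\end{thm}

The proofs use the sets
\[
A(q,\gamma,\psi):=\{t\in\bbT:\norm{qt-\gamma}<\psi\},\qquad q\in\bbN,\quad\gamma\in\bbR,\quad0<\psi\le\tfrac12 .
\]
Such a set has measure $2\psi$. It consists of $q$ disjoint arcs of radius $\psi/q$, centered at the points $(j+\gamma)/q$, $j\in[q]$.

\section{Proof of Theorem \ref{t:neg}}

Put $u_j=2^{-j}\varphi(2^{j+1})$. As $\varphi$ is monotone, $\sum u_j<\infty$. Choose $w_j\ge1$ with $w_j\to\infty$ and $\sum w_j^2u_j<\infty$, and then $j_0$ with $\sum_{j\ge j_0}2w_j^2u_j<\eps$. In particular $w_j2^{-j}<\frac12$ for $j\ge j_0$. The compact set
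\[
\cS=\bbT\setminus\bigcup_{j\ge j_0}\ \bigcup_{\ell\le w_j\varphi(2^{j+1})}A(\ell,0,w_j2^{-j})
\]
has measure greater than $1-\eps$.

Suppose that $\{M+\ell,\ldots,M+N\ell\}\subset\Lambda$, where $\ell\le K\varphi(N)$ with $K$ fixed, and let $2^j\le N<2^{j+1}$. For large $N$ we have $j\ge j_0$ and $w_j\ge K$, so $\norm{\ell t}\ge w_j2^{-j}$ on $\cS$. Since $|\sum_{k=1}^Ne(kx)|\le1/(2\norm{x})$,
\[
\frac1N\int_{\cS}\Big|\sum_{k=1}^Ne\big((M+k\ell)t\big)\Big|^2dt\le\frac1N\int_{\norm{x}\ge w_j2^{-j}}\frac{dx}{4\norm{x}^2}\le\frac1{2w_j}.
\]
The right side tends to zero as $N\to\infty$, so $E(\Lambda)$ has no positive lower bound. \qed

\section{Proof of Theorem \ref{t:main}}

If a progression of step $q$ and length $N$ is far from orthogonal on $\cS$, then $\cS$ has the wrong density in some set $A(q,\gamma_q,\psi)$, with $\psi$ of order $1/N$. We have no control over $\gamma_q$. We want to show, by a second moment estimate, that this cannot happen for too many $q$.

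The difficulty is that the sets corresponding to $q$ and $r$ may overlap heavily when $\gcd(q,r)$ is large. For $\gamma_q=0$ the classical remedy is to keep only the arcs centered at reduced fractions, and W. Schmidt \cite{Sch} found a substitute for constant $\gamma_q$. We simply discard every arc involved in a harmful overlap. The new ingredient, Lemmas \ref{l:rigid} and \ref{l:count}, shows that few arcs are lost, whatever the sequence $\gamma_q$.

We need two elementary tools. The first is a form of a well-known lemma of Vinogradov (compare \cite{GT}, Lemma 3.2).

\begin{lem}\label{l:vin}
Let $0<\rho\le1$, $0<\xi\le\rho^2/16$, and let $X\ge8/\rho$ be an integer. If $\norm{a\theta}\le\xi$ for at least $\rho X$ values $a\in[X]$, then there is an integer $1\le s\le1/\rho$ with
\[
\norm{s\theta}\le\frac{8\xi}{\rho^2X}.
\]
\end{lem}

\begin{proof}
Among these values of $a$ together with $0$, two differ by some $1\le s\le1/\rho$. Then $u:=\norm{s\theta}\le2\xi$, and we may assume $u>0$. Each of our values satisfies $\norm{au}=\norm{as\theta}\le\xi/\rho$. At most $Xu+2$ integers lie within $\xi/\rho$ of $[0,Xu]$, and each of them accounts for at most $2\xi/(\rho u)+1$ values of $a$. Hence
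\[
\rho X\le\frac{2\xi X}{\rho}+Xu+2+\frac{4\xi}{\rho u}\le\frac{\rho X}2+\frac{4\xi}{\rho u}.\qedhere
\]
\end{proof}

\begin{lem}\label{l:pair}
Let $T\ge8$ and $T^3\le K\le X$ be integers. Let $V\subset[X]$ and $U_b\subset[X]$, $b\in V$, be sets with at least $X/T$ elements each. Then there are $b,b'\in V$ with
\[
K/T^3\le b'-b\le K,\qquad\#(U_b\cap U_{b'})\ge X/T^3 .
\]
\end{lem}

\begin{proof}
Cover $[X]$ by at most $2X/K$ blocks of $K$ consecutive integers. One block contains at least $K/(2T)$ elements of $V$. Let $d=\lfloor K/(4T^2)\rfloor\ge K/T^3$. Taking every $d$-th of these elements, we obtain $2T$ elements of $V$ with mutual distances in $[d,K]$. Let $m$ be the largest size of an intersection of two of the corresponding sets $U_b$. Counting their union gives $X\ge2X-\binom{2T}2m$, so $m\ge X/(2T^2)\ge X/T^3$.
\end{proof}

We regard a set $G\subset[X]\times[X]$ as a bipartite graph, with edges $(a,b)$ joining two disjoint copies of $[X]$. If $\#G\ge2X^2/T$, then $G$ has a non-empty subgraph in which all degrees are at least $X/T$. Indeed, deleting vertices of smaller degree one at a time removes fewer than $2X^2/T$ edges. We call this \emph{pruning}.

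A linear sequence $\gamma_a=\beta a$ satisfies $b\gamma_a-a\gamma_b=0$. The next lemma is an approximate converse. It is essential that the error in the conclusion is divided by $X$.

\begin{lem}\label{l:rigid}
Let $M\ge8$, $T=M^9$ and $X>T^4$ be integers, let $0<\delta\le T^{-14}$, and let $\gamma_1,\ldots,\gamma_X\in\bbR$. Suppose that $G\subset[X]\times[X]$ has at least $2X^2/M$ edges, and that each edge $(a,b)$ satisfies
\begin{equation}\label{e:edge}
a>X/2,\qquad\norm{b\gamma_a-a\gamma_b}\le\delta .
\end{equation}
Then $G$ has a non-empty subgraph $H\subset U\times V$, in which all vertices of $U$ and $V$ have degree at least $X/T$, and there are $h\in[T]$ and $\beta\in\bbR$ such that
\[
\norm{h\gamma_a-\beta a}\le T^5\delta/X\qquad(a\in U).
\]
\end{lem}

\begin{proof}
\emph{Step 1: the subgraph.} We pass to common neighborhoods, as in the method of dependent random choice (see \cite{FS}). Prune $G$ to a graph $G_1$ with degrees at least $X/M$. Lemma \ref{l:pair}, with $M$ in place of $T$ and $K=M^3$, gives vertices $b_0$ and $b_0+h$, $1\le h\le M^3$, whose set $U_0$ of common neighbors in $G_1$ has at least $X/M^3$ elements.

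Let $\nu(b)$ be the number of $G_1$-neighbors of $b$ in $U_0$. Then $\sum_b\nu(b)\ge X^2/M^4$, and by the Cauchy--Schwarz inequality
\[
\sum_{a\in U_0}\ \sum_{b:\,(a,b)\in G_1}\nu(b)=\sum_b\nu(b)^2\ge X^3/M^8 .
\]
So for some $a_0\in U_0$ there are at least $X^2/M^8\ge2X^2/T$ edges between $U_0$ and the neighbors of $a_0$. Prune the graph formed by these edges to get $H\subset U\times V$ with degrees at least $X/T$. Note that $U\subset U_0$, and that $(a_0,b)\in G$ for every $b\in V$.

\emph{Step 2: a rough approximation.} Put $D=\gamma_{b_0+h}-\gamma_{b_0}$. For $a\in U_0$, subtracting the relations \eqref{e:edge} for $b_0+h$ and $b_0$ gives $h\gamma_a-aD\equiv w_a\pmod1$ with $|w_a|\le2\delta$. Define
\[
\beta=D+\frac{w_{a_0}}{a_0},\qquad u_a=w_a-\frac a{a_0}w_{a_0},\qquad v_b=h\gamma_b-\beta b .
\]
Then $u_a\equiv h\gamma_a-\beta a\pmod1$ and $u_{a_0}=0$. Since $a/a_0<2$, we have $|u_a|\le6\delta$. Also $bu_a-av_b\equiv h(b\gamma_a-a\gamma_b)\pmod1$, so
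\begin{equation}\label{e:uv}
\norm{bu_a-av_b}\le T\delta\qquad\big((a,b)\in G,\ a\in U_0\big).
\end{equation}

\emph{Step 3: improving the approximation.} Let $\eta=\max_{a\in U}|u_a|$ be attained at $a_*$. We may assume $\eta>0$. Set
\[
K=\min\big(X,\lfloor T^{-8}/\eta\rfloor\big).
\]
As $\eta\le6T^{-14}$, we have $K\ge T^3$. Apply Lemma \ref{l:pair} to the set of $H$-neighbors of $a_*$, taking for $U_b$ the set of $H$-neighbors of $b$. We get $b,b'\in V$ with $d:=b'-b\in[K/T^3,K]$, whose common neighbors form a set $U'\subset U$ with $a_*\in U'$ and $\#U'\ge X/T^3$.

Put $\theta=v_{b'}-v_b$. By \eqref{e:uv} and the choice of $K$,
\begin{equation}\label{e:theta}
\norm{du_a-a\theta}\le2T\delta,\qquad|du_a|\le T^{-8}\qquad\big(a\in U'\cup\{a_0\}\big).
\end{equation}
In particular $\norm{a\theta}\le2T^{-8}$ on $U'$. Lemma \ref{l:vin}, with $\rho=T^{-3}$ and $\xi=2T^{-8}$, gives $s\in[T^3]$ and a real number $\theta'\equiv s\theta\pmod1$ with $|\theta'|\le16T^{-2}/X$. For $a\in U'\cup\{a_0\}$ we then have
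\[
|sdu_a-a\theta'|\le T^{-5}+16T^{-2}<\tfrac12 .
\]
So the absolute value on the left equals the distance to $\bbZ$, and \eqref{e:theta} yields
\[
|sdu_a-a\theta'|\le2sT\delta .
\]
Taking $a=a_0$ we get $|\theta'|\le2sT\delta/a_0$. Taking $a=a_*$ we then get $sd\eta\le6sT\delta$. Therefore
\[
K\eta\le T^3d\eta\le6T^4\delta\le T^5\delta .
\]
If $K=\lfloor T^{-8}/\eta\rfloor$, then $K\eta\ge T^{-8}/2>T^{-9}\ge T^5\delta$, which is impossible. Hence $K=X$ and $\eta\le T^5\delta/X$.
\end{proof}

From now on $\tau:=1/126$. We show that few of the points $(j+\gamma_a)/a$ can be very near a point $(k+\gamma_b)/b$ with $b$ coprime to $a$.

\begin{lem}\label{l:count}
Let $\{\gamma_a\}_{a\in\bbN}$ be a real sequence and $\delta>0$. Let $n(a)$ be the number of $j\in[a]$ for which there are $b\in[a]$ and $k\in\bbZ$ with
\begin{equation}\label{e:near}
\gcd(a,b)=1,\qquad|b(j+\gamma_a)-a(k+\gamma_b)|\le\delta .
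\end{equation}
Then for every $X\in\bbN$
\[
\sum_{X/2<a\le X}n(a)\le8X^2\big(\delta^\tau+X^{-\tau}\big).
\]
\end{lem}

\begin{proof}
Let $Y=\min(1/\delta,X)^\tau$. The sum is at most $X^2$, so we may assume $Y\ge8$. Put $M=\lfloor Y\rfloor$ and $T=M^9$, so that $\delta\le T^{-14}$ and $X\ge T^{14}$. It suffices to show that the sum is less than $2X^2/M$. Suppose it is not.

For each pair $(a,j)$ counted in the sum, choose $b,k$ satisfying \eqref{e:near}, and draw the edge $(a,b)$ with label $j$. Since $\delta<\frac12$, the pair $(a,b)$ determines the integer $bj-ak$, and hence, by coprimality, determines $j\in[a]$. So the resulting graph $G$ has at least $2X^2/M$ edges. Different edges at a vertex $a$ carry different labels, and all edges satisfy \eqref{e:edge}.

Take $H,U,V,h,\beta$ from Lemma \ref{l:rigid}, and write for $a\in U$
\[
h\gamma_a=\beta a+p_a+u_a,\qquad p_a\in\bbZ,\quad|u_a|\le T^5\delta/X .
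\]
Each $b\in V$ has at least $X/T$ neighbors $a$ in $H$, and they satisfy
\[
\norm{a(h\gamma_b-\beta b)}\le h\delta+b|u_a|\le2T^5\delta .
\]
By Lemma \ref{l:vin}, with $\rho=1/T$ and $\xi=2T^5\delta$, there is $s_b\in[T]$ such that
\[
s_bh\gamma_b=s_b\beta b+p'_b+u'_b,\qquad p'_b\in\bbZ,\quad|u'_b|\le16T^7\delta/X .
\]
Now let $(a,b)$ be an edge of $H$, with its $j$ and $k$, and put $s=s_b$. When we multiply \eqref{e:near} by $sh$, the terms containing $\beta$ cancel, and we obtain
\[
\big|bs(hj+p_a)-a(shk+p'_b)\big|\le sh\delta+bs|u_a|+a|u'_b|\le(T^2+T^6+16T^7)\delta<1 .
\]
The integer on the left is therefore zero. As $\gcd(a,b)=1$, it follows that
\[
shj\equiv-sp_a\pmod a .
\]
For fixed $a$ and $s$ this congruence has at most $sh\le T^2$ solutions $j\in[a]$, and there are $T$ possible values of $s$. So the edges of $H$ at $a$ carry at most $T^3$ labels. But there are at least $X/T>T^3$ such edges, with distinct labels. This is a contradiction.
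\end{proof}

We will work with integers that have no small prime factors. Their density is controlled by a classical estimate of Mertens (see \cite{HW}, Thm. 429).

\begin{thmA}
For $z\ge2$ one has $\prod_{p\le z}(1-1/p)\ge1/(C\log z)$, the product being over primes.
\end{thmA}

Here is the main lemma.

\begin{lem}\label{l:main}
Let $\psi(1)\ge\ldots\ge\psi(Q)>0$, with $\psi(q)\le1/(2q)$, and let $A_q=A(q,\gamma_q,\psi(q))$ with arbitrary real $\gamma_q$. Suppose that for some $\cS\subset\bbT$ and $\eps>0$
\begin{equation}\label{e:dev}
\big|\,|\cS\cap A_q|-|\cS||A_q|\,\big|\ge\eps|A_q|\qquad(q\in[Q]).
\end{equation}
Then $\sum_{q\le Q}\psi(q)\le C(\eps)$.
\end{lem}

\begin{proof}
Write $m_q=|A_q|=2\psi(q)\le1/q$ and $W=\sum_{q\le Q}m_q$. Set $\gamma_q=0$ for $q>Q$. Since $m_q$ is non-increasing, summation by parts gives, for real $f$, $\alpha$ and $L\ge0$,
\begin{equation}\label{e:abel}
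\sum_{q\le x}f(q)\le\alpha x+L\ \text{ for all }x\in[Q]\quad\Longrightarrow\quad\sum_{q\le Q}f(q)m_q\le\alpha W+L .
\end{equation}

\emph{Step 1: choice of the denominators.} Let $z\ge2$ be a number depending only on $\eps$, to be fixed at the end. Put
\[
\Pi=\prod_{p\le z}p,\qquad\kappa=\prod_{p\le z}(1-1/p).
\]
We may assume $W\ge2\Pi/\kappa$. At least $\kappa x-\Pi$ integers in $[x]$ are coprime to $\Pi$. By \eqref{e:abel}, applied to minus their indicator, the sum of $m_q$ over such $q\le Q$ is at least $\kappa W/2$.

Replacing $\cS$ by its complement changes the sign of the difference in \eqref{e:dev}. So we may assume that there is a set $\cQ\subset[Q]$ of integers coprime to $\Pi$ such that
\begin{equation}\label{e:Q}
W_0:=\sum_{q\in\cQ}m_q\ge\frac{\kappa W}4,\qquad|\cS\cap A_q|\le(|\cS|-\eps)m_q\quad(q\in\cQ).
\end{equation}

\emph{Step 2: discarding arcs.} For $r<q$ in $\cQ$ we write
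\[
g=\gcd(q,r),\qquad q=ga,\qquad r=gb,
\]
and call the pair \emph{close} if $r>q/\sqrt g$. For a close pair both $g$ and $a$ exceed $1$. Both divide $q$, so they exceed $z$.

Remove from $A_q$ each of its $q$ arcs that meets some $A_r$ with $r<q$ close to $q$. Let $A'_q$ be what remains, and let $\omega(q)$ be the proportion of arcs removed. Put $\omega(q)=0$ for $q\notin\cQ$.

Suppose that the arc centered at $(j+\gamma_q)/q$ is removed because of $r$. Then for some $k\in\bbZ$
\[
\Big|\frac{j+\gamma_q}q-\frac{k+\gamma_r}r\Big|<\frac1{2q^2}+\frac1{2r^2}\le\frac1{r^2},
\]
and after multiplying by $gab$,
\[
|b(j+\gamma_{ga})-a(k+\gamma_{gb})|<\frac q{gr}<g^{-1/2}.
\]
The existence of a $k$ satisfying the last inequality depends only on $j$ modulo $a$. Let $n_g(a)$ be the count in Lemma \ref{l:count} for the sequence $\{\gamma_{ga}\}_{a\in\bbN}$ and $\delta=g^{-1/2}$. We have shown that
\[
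\omega(q)\le\sum_{\substack{ga=q\\ g,a>z}}\frac{n_g(a)}a .
\]
Split the values of $a$ into ranges $X/2<a\le X$, with $X$ running over powers of $2$. By Lemma \ref{l:count},
\begin{align*}
\sum_{q\le x}\omega(q)&\le16\sum_{\substack{g,X>z\\ gX\le2x}}X\big(g^{-\tau/2}+X^{-\tau}\big)\\
&\le64x\sum_{g>z}g^{-1-\tau/2}+32x\sum_{X>z}X^{-\tau}\le C_0z^{-\tau/2}x,
\end{align*}
with an absolute constant $C_0$. Put $F=\sum_{q\in\cQ}\one_{A'_q}$. By \eqref{e:abel},
\begin{equation}\label{e:first}
\int_{\bbT}F=W_0-\sum_{q\le Q}\omega(q)m_q\ge W_0-C_0z^{-\tau/2}W .
\end{equation}

\emph{Step 3: the second moment.} For a close pair, $A'_q\cap A'_r=\emptyset$. For the other pairs $r<q$ we use the standard overlap estimate (compare \cite{MR})
\begin{equation}\label{e:overlap}
|A_q\cap A_r|=\int_{A_q}\frac1q\sum_{j=1}^q\one_{A_r}\Big(t+\frac jq\Big)dt\le m_q\Big(m_r+\frac1a\Big).
\end{equation}
The equality holds because $A_q$ has period $1/q$. For the inequality, note that $r(t+j/q)=rt+bj/a$ runs $g$ times through $a$ equally spaced points of $\bbT$, and an arc of length $m_r$ contains at most $am_r+1$ of them.

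Fix $q$ and a divisor $g$ of $q$. A pair that is not close has $b\le a/\sqrt g$, so the terms $1/a$ coming from such pairs add up to at most $g^{-1/2}$. Moreover,
\[
\sum_{q\le x}\sum_{g\mid q}g^{-1/2}\le x\sum_{g\ge1}g^{-3/2}\le3x .
\]
From \eqref{e:overlap} and \eqref{e:abel} we conclude that
\begin{equation}\label{e:second}
\int_{\bbT}F^2\le W_0+W_0^2+2\sum_{q\le Q}m_q\sum_{g\mid q}g^{-1/2}\le W_0^2+7W .
\end{equation}

\emph{Step 4: conclusion.} By \eqref{e:Q}, $\int_{\cS}(W_0-F)\ge\eps W_0$. The Cauchy--Schwarz inequality, \eqref{e:first} and \eqref{e:second} give
\[
\eps^2W_0^2\le\int_{\bbT}(F-W_0)^2\le7W+2C_0z^{-\tau/2}WW_0 .
\]
Since $W_0\ge\kappa W/4$,
\[
\eps^2\le\frac{112}{\kappa^2W}+\frac{8C_0z^{-\tau/2}}\kappa .
\]
By Theorem A we can fix $z=z(\eps)$ so that the last term is at most $\eps^2/2$. Then $W\le224/(\kappa\eps)^2$.
\end{proof}

We return to exponentials. Fix $\cS$ and $0<\eps<|\cS|$. Call the block
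\[
B(\ell,N):=\{\ell,2\ell,\ldots,N\ell\}
\]
\emph{$\eps$-good} if $E(B(\ell,N))$ has bounds $|\cS|-\eps$ and $|\cS|+\eps$ in $L^2(\cS)$.

\begin{lem}\label{l:bad}
Suppose that $B(\ell,N)$ is not $\eps$-good, and let $0<\psi\le\eps/(4\pi N)$. Then for some $\gamma$ the set $A=A(\ell,\gamma,\psi)$ satisfies
\[
\big|\,|\cS\cap A|-|\cS||A|\,\big|\ge\tfrac\eps2|A| .
\]
\end{lem}

\begin{proof}
Suppose there is no such $\gamma$. Let $P(t)=\sum_{k=1}^Na_ke(kt)$ with $\sum|a_k|^2=1$, and put
\[
f=|P|^2,\qquad\tilde f(t)=\frac1{2\psi}\int_{-\psi}^\psi f(t+y)\,dy .
\]
We have $\int_{\bbT}f=1$ and $\norm{f'}_{L^1(\bbT)}\le2\norm{P}_{L^2(\bbT)}\norm{P'}_{L^2(\bbT)}\le4\pi N$. Hence
\[
\int_{\bbT}|f(\ell t)-\tilde f(\ell t)|\,dt=\int_{\bbT}|f-\tilde f|\le\frac1{2\psi}\int_{-\psi}^\psi4\pi N|y|\,dy\le\frac\eps2 .
\]
By Fubini's theorem,
\[
\int_{\cS}\tilde f(\ell t)\,dt=\int_{\bbT}f(\gamma)\,\frac{|\cS\cap A(\ell,\gamma,\psi)|}{2\psi}\,d\gamma,
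\]
which is within $\eps/2$ of $|\cS|$. So $\int_{\cS}|P(\ell t)|^2dt$ is within $\eps$ of $|\cS|$ for every such $P$. This means that the block is $\eps$-good, contrary to the hypothesis.
\end{proof}

\begin{lem}\label{l:steps}
For every $N$ there is an $\eps$-good block $B(\ell,N)$. The least possible step $\ell_N$ is non-decreasing in $N$, and $\sum\ell_N/N^2\le C(\eps)$.
\end{lem}

\begin{proof}
For the moment put $\ell_N=\infty$ if there is no good block of length $N$. A good block stays good when shortened, so $\ell_N$ is non-decreasing. Let
\[
N(q)=\min\{N:\ell_N>q\},
\]
with $\min\emptyset=\infty$. This is non-decreasing in $q$, and
\begin{equation}\label{e:dual}
\sum_{N\ge1}\frac{\ell_N-1}{N^2}=\sum_{q\ge1}\ \sum_{N\ge N(q)}\frac1{N^2}\le\sum_{q\ge1}\frac2{N(q)} .
\end{equation}
Take any $Q$ with $N(Q)<\infty$, and for $q\in[Q]$ set
\[
\chi(q)=\frac\eps{4\pi N(q)},\qquad\psi(q)=\min\Big(\chi(q),\frac1{2q}\Big).
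\]
None of the blocks $B(q,N(q))$ is $\eps$-good. So Lemmas \ref{l:bad} and \ref{l:main} give $\sum_{q\le Q}\psi(q)\le L$, where $L$ depends only on $\eps$.

It remains to compare $\chi$ with $\psi$. Suppose that $y:=2q\chi(q)>1$, so that $\chi(q)=y\psi(q)$. For $q/y\le n\le q$ we have $1/(2n)\le\chi(q)\le\chi(n)$, and hence $\psi(n)=1/(2n)$. As $q/y\ge1$, the least such $n$ is at most $2q/y$. Therefore $L\ge\frac12\log(y/2)$.

Thus $\chi(q)\le2e^{2L}\psi(q)$ for all $q\in[Q]$, and $\sum_{q\le Q}\chi(q)\le2Le^{2L}$. Since $Q$ was arbitrary, the right side of \eqref{e:dual} is at most $C(\eps)$. In particular every $\ell_N$ is finite.
\end{proof}

To complete the proof of Theorem \ref{t:main} we place the blocks far apart, as in (\cite{LO}, Lemma 8). Apply Lemma \ref{l:steps} with $\eps/2$ in place of $\eps$, and let
\[
\Lambda=\bigcup_{N\ge1}\Lambda_N,\qquad\Lambda_N=M_N+B(\ell_N,N).
\]
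Property (i) holds for any integers $M_N$. Since $\widehat{\one_{\cS}}(n)\to0$ as $|n|\to\infty$, we can choose them one after another so that $\Lambda_N$ lies to the right of the earlier blocks and
\[
\sum_{\lambda\in\Lambda_N}\ \sum_{\mu\in\Lambda_1\cup\ldots\cup\Lambda_{N-1}}\big|\widehat{\one_{\cS}}(\lambda-\mu)\big|^2\le\frac{\eps^2}8\,2^{-N}.
\]
Take finitely many coefficients with $\sum|a_\lambda|^2=1$, and expand
\[
\int_{\cS}\Big|\sum_{\lambda\in\Lambda}a_\lambda e(\lambda t)\Big|^2dt=\sum_{\lambda,\mu\in\Lambda}a_\lambda\overline{a_\mu}\,\widehat{\one_{\cS}}(\mu-\lambda).
\]
The blocks are translates of $(\eps/2)$-good ones, so the terms with $\lambda,\mu$ in the same block add up to a number within $\eps/2$ of $|\cS|$. By the Cauchy--Schwarz inequality, the sum of the remaining terms has modulus at most $\big(2\sum_N\eps^22^{-N}/8\big)^{1/2}=\eps/2$. This proves (ii). \qed

\section{Proof of Theorem \ref{t:iff}}

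(a) If $\sum\varphi(N)/N^2=\infty$, then the steps in Theorem \ref{t:main} satisfy $\ell_N\le\varphi(N)$ for infinitely many $N$. If the series converges, Theorem \ref{t:neg} provides a set with no such RS.

(b) If $\inf\varphi(N)/N>0$, then Theorem \ref{t:main} gives $\ell_N=o(\varphi(N))$. Otherwise choose $N_1<N_2<\ldots$ with $\varphi(N_i)\le2^{-i}N_i$, and put
\[
\varphi^*(N)=1+\sum_{i:\,N_i\le N}\varphi(N_i).
\]
This function is non-decreasing, $\varphi^*(N_i)\ge\varphi(N_i)$, and
\[
\sum_N\frac{\varphi^*(N)}{N^2}\le2+\sum_i\frac{2\varphi(N_i)}{N_i}<\infty .
\]
Let $\cS$ be the set given by Theorem \ref{t:neg} for $\varphi^*$. No RS in $L^2(\cS)$ contains progressions of all the lengths $N_i$ with steps $O(\varphi(N_i))$. \qed

\section{Proof of Theorem \ref{t:kh}}

Suppose that the conclusion fails. Then for some $q_0\in\bbN$ the set
\[
\{t\in\bbT:\norm{qt-\gamma_q}\ge\psi(q)\ \text{ for all }q>q_0\}
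\]
has measure $2\eps>0$. Define
\[
\psi_1(q)=\min\Big(\psi(q),\frac1{2q},\frac\eps{2q_0}\Big),\qquad A_q=A(q,\gamma_q,\psi_1(q)).
\]
The function $\psi_1$ is positive and non-increasing. For large $j$ we have $2^j\psi_1(2^j)=\min(2^j\psi(2^j),\frac12)$, so $\sum\psi_1(q)=\infty$ by Cauchy's condensation test.

The sets $A_1,\ldots,A_{q_0}$ have total measure at most $\eps$. Hence $\cS=\bbT\setminus\bigcup_{q\ge1}A_q$ has measure at least $\eps$. It is disjoint from every $A_q$, so \eqref{e:dev} holds for every $Q$. Lemma \ref{l:main} now gives $\sum\psi_1(q)\le C(\eps)$, a contradiction. \qed

\end{document}
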